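\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\WG}{\mathbb W}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}

\begin{document}

\title{Energy Cascade and Growth of the Highest Energy\\ for the 3D Incompressible Elastodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This article studies the transfer of energy between frequencies in 3D incompressible Hookean elastodynamics. For small localized data on $\R^3$, Lei and Wang proved that the highest-order energy stays bounded. We show that the null structure of the system does not prevent an energy cascade. On $\R^3$ and on the waveguide $\T^2\times\R$, we construct smooth solutions of arbitrarily small amplitude which carry any prescribed fraction $1-\eta$ of their energy from a fixed bounded set of frequencies to arbitrarily high frequencies. On the waveguide we deduce that the highest-order energy is unbounded for a dense $G_\delta$ set of smooth data, and hence for data arbitrarily close to equilibrium. Such a solution either blows up in finite time or is unbounded in every $H^s$, $s>0$. The proof combines a cubic form of the equations, a family of resonances given by squares of Gaussian integers, and a network of colliding wave packets built in reversed time.
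\end{abstract}

\section{Introduction}

This article asks whether the Sobolev norms of classical solutions to incompressible elastodynamics can really grow. For a Hookean material, the velocity $v$ and the deformation gradient $F=I+G$ satisfy
\begin{equation}\label{E}
\begin{cases}
\partial_tv+v\cdot\nabla v+\nabla p=\nabla\cdot(FF^T),\\
\partial_tF+v\cdot\nabla F=\nabla v\,F,\\
\nabla\cdot v=0,\qquad \nabla\cdot F^T=0.
\end{cases}
\end{equation}
Sideris and Thomases \cite{ST} obtained global small solutions on $\R^3$, with a bound on the highest-order energy that grows in time. Alinhac \cite{Al} suggested that growth of this kind may be genuine. Lei and Wang \cite{LW} excluded it for small localized data. The energy is also bounded for Lei's two-dimensional solutions \cite{Lei,Cai} and for 2D quasilinear waves under null conditions \cite{DLL,Li}, whereas growth occurs for some weak null equations \cite{DP}. More recently, Zhang and Zhou \cite{ZZ} proved global existence and a uniform bound for \eqref{E} on $\R^n$ when the data are small in the critical Besov space, without any weight.

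We prove two results in the opposite direction. The domain is $\R^3$ or the waveguide $\WG=\T^2\times\R$, where $\T=\R/2\pi\Z$. We write $u=(v,G)$ and $\|\cdot\|=\|\cdot\|_{L^2}$. The energy $\|u(t)\|^2$ is conserved. The physical initial data form the closed subset
\[
\mathcal A=\{(v,G)\in H^\infty:\ \nabla\cdot v=0,\ \det F=1,\ \text{the rows of $F^{-1}$ are curl free}\}
\]
of the Fr\'echet space $H^\infty=\bigcap_KH^K$. Let $\Pi_{>M}$ be the Fourier projection onto frequencies of modulus greater than $M$.

\begin{theorem}\label{T1}
Let the domain be $\R^3$ or $\WG$. For every $\eta\in(0,1)$ there is $\Lambda=\Lambda(\eta)$ with the following property. Given any $M>0$, $K\ge3$ and $\epsilon>0$, there is a smooth solution of \eqref{E} on an interval $[0,T]$, with nonzero compactly supported data $u_0\in\mathcal A$, such that
\begin{equation}\label{cascade}
\|\Pi_{>\Lambda}u_0\|_{H^K}\le\epsilon\|u_0\|,\qquad
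\|\Pi_{>M}u(T)\|^2\ge(1-\eta)\|u_0\|^2,
\end{equation}
and $\sup_{[0,T]}\|u(t)\|_{C^K}\le\epsilon$. On $\WG$ one also has $\sup_{[0,T]}\|u(t)\|_{H^K}\le\epsilon$.
\end{theorem}

The point is that $\Lambda$ does not depend on $M$. In particular, no estimate $\|u(t)\|_{H^s}\le C\|u_0\|_{H^K}$ with $s>0$ holds on $\R^3$ for solutions of small amplitude, however large $K$ is. These solutions on $\R^3$ are spread over a large region, so there is no conflict with \cite{LW,ZZ}. On the waveguide the uniform bound fails even for data that are small in Sobolev norms, and it fails generically. Let $T^*$ denote the maximal time of existence.

\begin{theorem}\label{T2}
Let the domain be $\WG$. There is a dense $G_\delta$ subset $\mathcal G$ of $\mathcal A$ such that, for every $u_0\in\mathcal G$, either $T^*<\infty$, or
\[
\limsup_{t\to\infty}\|u(t)\|_{H^s}=\infty\qquad\text{for every }s>0.
\]
In both cases $\sup_{0\le t<T^*}\|u(t)\|_{H^K}=\infty$ for every $K\ge3$. Moreover, given $K$, $s>0$ and $\epsilon>0$, there are compactly supported data $u_0\in\mathcal A$ and $T<T^*$ with
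$\|u_0\|_{H^K}\le\epsilon$ and $\|u(T)\|_{H^s}\ge\epsilon^{-1}$.
\end{theorem}

The range $s>0$ is optimal by conservation of energy. We do not decide which alternative holds for a given $u_0\in\mathcal G$, and we obtain no rate of growth. We claim no smallness in weighted norms. The regularity problem for large data on $\R^3$ is not settled here.

The search for growing Sobolev norms in Hamiltonian equations was promoted by Bourgain \cite{Bo}. For the cubic Schr\"odinger equation on $\T^2$, Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} obtained growth by an arbitrarily large factor. There the initial frequencies increase with the factor, and smallness is measured in the norm that grows. Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV} then constructed global solutions on $\T^2\times\R$ that are initially small and later unbounded in $H^s$, $s\ge30$. This is the closest precedent for Theorem \ref{T2}. Generic growth for smooth data is known for the integrable Szeg\H{o} equation \cite{GG}, whose dynamics were used on a waveguide in \cite{Xu}. Finite growth has been obtained for a quasilinear Schr\"odinger equation \cite{MM} and for water waves with constant vorticity \cite{LMMT}. Our construction uses neither the toy model of \cite{CKSTT} nor integrability. It starts from a fixed range of frequencies and moves almost all of the energy.

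The proof has three ingredients. The first is that the divergence free part of the displacement solves a cubic wave equation with no loss of derivatives. This rests on the Lagrangian formulation of \cite{Lei,ZZ}. It lets us justify, in the Wiener algebra as in \cite{JMR}, a system of transport equations in one space variable for packets that travel almost horizontally. The second is a family of resonances. Applying the rotation of the $3$--$4$--$5$ triangle to Gaussian integers, we split any large square frequency into two smaller ones, with the help of a wave of bounded frequency. The third, and main, ingredient is a construction in reversed time. We show that a packet of \emph{arbitrary} shape can be converted into packets of lower frequency, one thin slice after another, by auxiliary packets of very small total energy. Since the shape is arbitrary, the step can be iterated without any control on the packets it produces. Each slice is converted by three-wave parametric amplification, a classical mechanism \cite{KRB}. The view of a cascade as a circuit of simple interactions is in the spirit of \cite{CKSTT,Tao}. The passage from finite growth to unbounded orbits by Baire's theorem follows Hani \cite{Ha}.

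The paper is arranged as follows. Sections 2 and 3 fix notation and collect elementary estimates. In Section 4 we eliminate the pressure. Section 5 gives the resonances, and Section 6 justifies the equations for the packets. Sections 7 and 8 analyze a single collision, and Section 9 assembles the collisions into a network. Theorems \ref{T1} and \ref{T2} are proved in Sections 10 and 11.

\section{Preliminaries}

In terms of the divergence free columns $F_j$ of $F$, system \eqref{E} reads
\[
\partial_tv+v\cdot\nabla v+\nabla p=\sum_jF_j\cdot\nabla F_j,\qquad
\partial_tF_j+v\cdot\nabla F_j=F_j\cdot\nabla v .
\]
For data in $\mathcal A$, the condition $\nabla\cdot F_j=0$ is Piola's identity. The system is symmetric, and the energy method for the Euler equations \cite[Chapter 3]{MB} gives the following standard facts.

\begin{lemma}\label{local}
Each $u_0\in\mathcal A$ has a unique maximal solution $u\in C([0,T^*);H^\infty)$. Its $L^2$ norm is constant, and its $H^3$ norm is unbounded if $T^*<\infty$.

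Let $K\ge3$. Suppose that $\tilde u$ satisfies the divergence constraints, is bounded by $B$ in $H^{K+1}$ on $[0,T]$, and solves \eqref{E} up to an error $e$. If
$\rho=\|u_0-\tilde u(0)\|_{H^K}+\|e\|_{L^1([0,T];H^K)}$
is small in terms of $B,T,K$, then $T^*>T$ and $\|u-\tilde u\|_{H^K}\le C(B,T,K)\rho$ on $[0,T]$.
\end{lemma}

We call data \emph{compact} if $v_0\in C_c^\infty$ is divergence free and $F_0=\nabla X_0\circ X_0^{-1}$, where $X_0$ is a volume preserving diffeomorphism equal to the identity outside a compact set. Such data belong to $\mathcal A$. Let $X(t,\xi)=\xi+U(t,\xi)$ solve $\partial_tX=v(t,X)$ with $X(0)=X_0$.

In the rest of this section and in Sections 3--6 we use the material variable $\xi=(\xi_h,\xi_3)$, so that $F=I+G=\nabla X$. Greek indices run from $0$ to $3$ and are summed, with $\Box=\partial^\alpha\partial_\alpha=\partial_t^2-\Delta$. Let $P$ be the Leray projection and $Q=I-P$. Set
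\[
Z_\alpha=\partial_\alpha U,\qquad W_\alpha=PZ_\alpha,\qquad Y=\Box U,\qquad A=\operatorname{adj}F .
\]
Thus $Z=u\circ X$, and $A$ is a quadratic polynomial in $G$.

The momentum equation is $F^TY=-\nabla(p\circ X)$. Piola's identity $\partial_jA_{ji}=0$ gives $\nabla\cdot(AZ_\alpha)=\partial_\alpha\det F=0$. Therefore
\begin{equation}\label{id}
P(F^TY)=0,\qquad Q(AZ_\alpha)=0,\qquad Q(AY)=-Q(\partial^\alpha A\,Z_\alpha),
\end{equation}
where the last identity is obtained by applying $\partial^\alpha$ to the second.

\section{Estimates in the Wiener Algebra}

Let $\delta>0$ be small. Put $\iota=\delta$ on $\WG$ and $\iota=\delta^5$ on $\R^3$. Let $B^K$ be the space with norm
\[
|f|_K=\|\langle k\rangle^K\hat f(k)\|_{L^1}+\iota\|f\|_{H^K},
\]
where $k$ ranges over $\Z^2\times\R$ or $\R^3$. Young's inequality gives, for $K\ge0$ and uniformly in $\delta$,
\begin{equation}\label{alg}
|fg|_K\lesssim|f|_K|g|_K,\qquad |Pf|_K+|Qf|_K+\|f\|_{C^K}\lesssim|f|_K .
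\end{equation}

Fix $q\in\R^J$. A \emph{profile} is a family of functions
\[
f(\xi)=\Phi(\xi_h,\ \delta\xi_3q,\ \delta^2\xi_3,\ \delta^4\xi_h),
\]
where $\Phi$ may depend on $t$ and $\delta$ but stays in a bounded subset of $C_c^\infty(\T^2\times\T^J\times\R\times\R^2)$. The last variable is omitted on $\WG$.

\begin{lemma}\label{prof}
Every profile satisfies $|f|_K\lesssim1$. Suppose that $\Phi$ consists of one Fourier mode in its periodic variables, with frequency $k\in\Z^2$ in $\xi_h$. If a bounded multiplier $\mathfrak p$ satisfies $|\mathfrak p((k,0)+\zeta)-\mathfrak p(k,0)|\lesssim|\zeta|$, then
\[
|\mathfrak p(D)f-\mathfrak p(k,0)f|_K\lesssim\delta .
\]
This applies to $P$ and $Q$ when $k\ne0$.
\end{lemma}

\begin{proof}
Expand $\Phi$ in a Fourier series in the periodic variables. The coefficients decay rapidly in $C_c^\infty$. Dilating the other variables preserves the $L^1$ norm of the Fourier transform and multiplies the $L^2$ norm by $\iota^{-1}$. This proves the first claim. For one mode, the same argument bounds $(\nabla-i(k,0))f$ by $C\delta$ in $B^K$, which gives the second.
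\end{proof}

\section{Elimination of the Pressure}

The next lemma closes the equations in terms of $W$ and shows that no quadratic term is left.

\begin{lemma}\label{red}
Let $K\ge3$. On a ball about $0$ in $B^K$ there are analytic maps
\[
\mathcal Z(W)=W+O(|W|_K^2),\qquad \mathcal N(W)=\mathcal N_3(W)+O(|W|_K^4),
\]
with values in $B^K$ and with $\mathcal N_3$ cubic. The radius and the bounds are independent of $\delta$. Every smooth solution with $|Z|_K$ small satisfies $Z=\mathcal Z(W)$ and
\begin{equation}\label{W}
\partial_tW_0-\sum_{i=1}^3\partial_iW_i=\mathcal N(W),\qquad \partial_tW_i=\partial_iW_0 .
\end{equation}
If $\nabla\cdot w=0$, then
\begin{equation}\label{N3}
\mathcal N_3(\partial w)=-P\big[(\nabla w)^T\,Q(\partial^\alpha w\cdot\nabla\partial_\alpha w)\big].
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{id}, $Z_\alpha=W_\alpha-Q((A-I)Z_\alpha)$. For any small array $W$, \eqref{alg} shows that this equation has a unique small solution $\mathcal Z(W)$, analytic in $W$.

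For an arbitrary array $Z$, let $G$ be the matrix with columns $Z_1,Z_2,Z_3$, and define
\[
A_\alpha=A'(G)[\nabla Z_\alpha],\qquad f=A^\alpha Z_\alpha,\qquad g=\operatorname{tr}(A^\alpha\nabla Z_\alpha),
\]
\[
\mathcal B(Z)=(1-\Delta)^{-1}(Qf-\nabla g).
\]
Since $f,g\in B^{K-1}$, the map $\mathcal B$ is a bounded polynomial from $B^K$ to $B^K$. It vanishes to second order at $0$.

For a solution we have $A_\alpha=\partial_\alpha A$, and $g=\nabla\cdot f$ by Piola's identity. Hence $\mathcal B(Z)=Qf$, and \eqref{id} gives
\[
Y+P(G^TY)+Q((A-I)Y)=-\mathcal B(Z).
\]
Solve this for $Y$ by a Neumann series and set $\mathcal N=-P(G^TY)$, with $Z=\mathcal Z(W)$. For a solution, $\mathcal N=PY$, which is \eqref{W}. Finally, the linear part of $A$ is $(\operatorname{tr}G)I-G$. So when $W=\partial w$ and $\nabla\cdot w=0$, the quadratic part of $Y$ is $Q(\partial^\alpha w\cdot\nabla\partial_\alpha w)$. This gives \eqref{N3}.
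\end{proof}

\section{Resonant Quartets}

For vectors $\kappa=(\omega,k)\in\R\times\R^2$, put $\langle\kappa,\kappa'\rangle=\omega\omega'-k\cdot k'$ and
\begin{equation}\label{M}
\mathcal M(\kappa,\kappa',\kappa'')=
\frac{\langle\kappa,\kappa'\rangle\,(k\wedge k')^2\,\big((k+k')\wedge k''\big)^2}{|k+k'|^2},
\end{equation}
with value $0$ if $k+k'=0$. Let $\mathcal T$ be half the sum of $\mathcal M$ over the six orderings of its arguments.

Suppose that four null vectors $\kappa,\kappa',\kappa'',\kappa'''$ have sum zero. Then $\langle\kappa,\kappa'\rangle=\langle\kappa'',\kappa'''\rangle$, and the last factor in the numerator of \eqref{M} equals $(k''\wedge k''')^2$. Thus $\mathcal T$ is a sum over the three pairings of the four vectors. It takes the same value on any three of them, and it is unchanged if all signs are reversed.

A \emph{packet} $j$ has a wave vector $k_j\in\Z^2\setminus\{0\}$, a frequency $\omega_j=|k_j|$ and a speed $\lambda_j\in\R$. We set $\kappa_j=(\omega_j,k_j)$. Four packets, labelled $0,1,2,3$, form a \emph{quartet} if no two of the $\kappa_j$ are proportional and
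\begin{equation}\label{res}
f_0+f_3=f_1+f_2\qquad\text{for each of}\quad f_j=k_j,\ \ \omega_j,\ \ \omega_j\lambda_j,\ \ \omega_j\lambda_j^2 .
\end{equation}
These relations survive a common affine change of the speeds. The coupling constant of the quartet is
\[
\nu=(\omega_0\omega_1\omega_2\omega_3)^{-3/2}\,\mathcal T(\kappa_0,\kappa_3,-\kappa_1).
\]
We identify $\Z^2$ with $\Z[i]$ and call $k$ a \emph{square} if $k=\zeta^2$ with $\zeta\in\Z[i]\setminus\{0\}$. Its frequency $|\zeta|^2$ is then an integer.

\begin{lemma}\label{quartet}
There is an absolute constant $C_1$ such that every sufficiently large square $k_0$ belongs to a quartet of squares with
\[
\omega_1,\omega_2\le\tfrac23\omega_0,\qquad \omega_3\le C_1,\qquad \nu\ne0,
\]
whose speeds $V_j$ satisfy $V_2<V_0=0<V_1<V_3$.
\end{lemma}

\begin{proof}
Let $k_0=\zeta^2$. For $r\equiv3\zeta\pmod5$ take $k_j=\zeta_j^2$, where
\[
\zeta_0=\zeta,\qquad \zeta_1=\frac{3\zeta+4r}5,\qquad \zeta_2=\frac{4\zeta-3r}5,\qquad \zeta_3=r .
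\]
These are Gaussian integers, and $\kappa_0+\kappa_3=\kappa_1+\kappa_2$. For $j\ne l$, the product $\langle\kappa_j,\kappa_l\rangle=2(\zeta_j\wedge\zeta_l)^2$ is a positive multiple of $(\zeta\wedge r)^2$.

Now regard $\mathcal T=\mathcal T(\kappa_0,\kappa_3,-\kappa_1)$ as a rational function of $(\zeta,r)\in\R^4$, with denominator
\[
d=|k_0+k_3|^2\,|k_0-k_1|^2\,|k_0-k_2|^2 .
\]
Let $\zeta=1$ and $r\to i$. Then $k_3\to-1$ and $k_1,-k_2\to e^{i\alpha}$, with $\sin\alpha=24/25$. The first pairing contributes $O(|k_0+k_3|^2)$. Hence
\[
\mathcal T\to-\frac{(1-\cos\alpha)\sin^4\alpha}{2(1-\cos\alpha)}-\frac{(1+\cos\alpha)\sin^4\alpha}{2(1+\cos\alpha)}=-\sin^4\alpha\ne0 .
\]
So the polynomial $(\zeta\wedge r)\,d^2\,\mathcal T$ is not identically zero. It is homogeneous and invariant under simultaneous rotation of $\zeta$ and $r$. For each $\zeta\ne0$ it is therefore a nonzero polynomial in $r$, of degree at most an absolute constant $D$. It cannot vanish on a $(D+1)\times(D+1)$ grid. We can thus choose $r\equiv3\zeta\pmod 5$ with $|r|^2\le C_1$, $\zeta\wedge r\ne0$ and $\nu\ne0$.

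As $\omega_0\to\infty$ we have $\omega_1/\omega_0\to9/25$ and $\omega_2/\omega_0\to16/25$. The speeds
\[
\lambda_0=-\sqrt{\omega_3/\omega_0},\quad \lambda_1=\sqrt{\omega_2/\omega_1},\quad
\lambda_2=-\sqrt{\omega_1/\omega_2},\quad \lambda_3=\sqrt{\omega_0/\omega_3}
\]
satisfy \eqref{res}, and they are in the required order when $\omega_0$ is large. Take $V_j=\lambda_j-\lambda_0$.
\end{proof}

\section{Approximation by Wave Packets}

Consider finitely many packets and a list of quartets among them, any two of which share at most one packet. With $D_j=\partial_\tau+\lambda_j\partial_y$, the \emph{envelope system} for complex amplitudes $a_j(\tau,y)$ is
\begin{equation}\label{env}
D_ja_j=i\sum_{l\ne j}\mu_{jl}|a_l|^2a_j+i\,\mathcal Q_j,\qquad
\mu_{jl}=\frac{\mathcal T(\kappa_j,\kappa_l,-\kappa_l)}{\omega_j^3\omega_l^3}\in\R .
\end{equation}
Each listed quartet contributes
\begin{equation}\label{Q}
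\nu\bar a_3a_1a_2,\qquad \nu\bar a_2a_0a_3,\qquad \nu\bar a_1a_0a_3,\qquad \nu\bar a_0a_1a_2
\end{equation}
to $\mathcal Q_0,\mathcal Q_1,\mathcal Q_2,\mathcal Q_3$, respectively. We call $N_j=\int|a_j|^2dy$ the \emph{action} of a packet and $\omega_jN_j$ its \emph{energy}. By \eqref{res}, the total energy is conserved. Where the terms \eqref{Q} vanish, the moduli $|a_j|$ are transported, and the phases are found by integrating along characteristics.

To localize horizontally on $\R^3$, we use families of solutions $a_j(\tau,y,\theta)$, $0\le\theta\le1$. We assume that they are smooth in all variables, compactly supported on $[0,\tau_1]\times\R\times[0,1]$, and zero at $\theta=0$. We also assume:
\begin{equation}\label{sparse}
\text{three different amplitudes have product zero unless they lie in one listed quartet.}
\end{equation}
Let $\chi\in C_c^\infty(\R^2;[0,1])$ on $\R^3$, and $\chi\equiv1$ on $\WG$. With $\nabla^\perp=(-\partial_2,\partial_1,0)$, define
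\[
\phi_j=k_j\cdot\xi_h+\delta\omega_j\lambda_j\xi_3-\omega_j\big(1+\tfrac12\delta^2\lambda_j^2\big)t,
\]
\begin{equation}\label{w}
\psi_j=\omega_j^{-3/2}a_j\big(\delta^3t,\delta^2\xi_3,\chi(\delta^4\xi_h)\big)e^{i\phi_j},\qquad
w=\delta^{3/2}\,\nabla^\perp\sum_j(\psi_j+\bar\psi_j).
\end{equation}
The field $w$ is divergence free and compactly supported. Both $\delta^{-3/2}w$ and $\delta^{-3/2}\partial w$ are profiles, with $q=(\omega_j\lambda_j)_j$.

Take the compact data in which $v_0=\partial_tw(0)$ and $X_0$ is the time one flow of $w(0)$. This flow lifts to the variables of a profile, where it is generated by a field of size $O(\delta^{3/2})$ in $C_c^\infty$. Taylor's formula then gives
\begin{equation}\label{data}
u_0=\partial w(0)+\delta^3(\text{profile}),\qquad Z(0)=\partial w(0)+\delta^3(\text{profile}).
\end{equation}

\begin{lemma}\label{WKB}
Let $K\ge3$. For small $\delta$, the solution with these data exists on $[0,\tau_1\delta^{-3}]$ and satisfies $|Z-\partial w|_K\lesssim\delta^{5/2}$ there.
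\end{lemma}

\begin{proof}
All errors are measured in $B^K$ by Lemma \ref{prof}. Since $(\partial_t\phi_j)^2-|\nabla\phi_j|^2=O(\delta^4)$,
\begin{equation}\label{box}
\Box\psi_j=-2i\delta^3\omega_j^{-1/2}(D_ja_j)e^{i\phi_j}+O(\delta^4).
\end{equation}

{\bf The cubic term.} Use signed indices, with $\kappa_{-j}=-\kappa_j$ and $\psi_{-j}=\bar\psi_j$. To leading order $w=i\delta^{3/2}\sum k_j^\perp\psi_j$, and $k^\perp\cdot k'=k\wedge k'$. Hence
\[
\partial^\alpha w\cdot\nabla\partial_\alpha w
=i\delta^3\sum_{j,l}\langle\kappa_j,\kappa_l\rangle(k_j\wedge k_l)\,k_l^\perp\,\psi_j\psi_l+O(\delta^4).
\]
The terms with $k_j+k_l=0$ vanish, so Lemma \ref{prof} applies to all the remaining ones:
\[
Q(\partial^\alpha w\cdot\nabla\partial_\alpha w)
=-i\delta^3\sum_{j,l}\langle\kappa_j,\kappa_l\rangle(k_j\wedge k_l)^2\frac{k_j+k_l}{|k_j+k_l|^2}\,\psi_j\psi_l+O(\delta^4).
\]
Multiply by $(\nabla w)^T$ and apply $-P$. The terms with $k=k_j+k_l+k_n=0$ again vanish. By \eqref{N3},
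\begin{equation}\label{cubic}
\mathcal N_3(\partial w)=\delta^{9/2}\sum_{j,l,n}\frac{ik^\perp}{|k|^2}\,
\mathcal M(\kappa_j,\kappa_l,\kappa_n)\,\psi_j\psi_l\psi_n+O(\delta^{11/2}).
\end{equation}

{\bf Resonant terms.} Call a term resonant if $\kappa=\kappa_j+\kappa_l+\kappa_n$ is null. If the three vectors are proportional, then $\mathcal M=0$. If exactly two packets occur and their vectors are not proportional, resonance forces one of them to occur with both signs. These terms give the coefficients $\mu_{jl}$.

If three packets occur, they lie in a listed quartet by \eqref{sparse}. The three pairwise products $\langle\cdot,\cdot\rangle$ of their vectors are positive. A signed sum is null only when one product equals the sum of the other two, and this fixes the signs up to an overall change. So the only resonant terms are \eqref{Q} and their conjugates. For these, $\phi_0+\phi_3=\phi_1+\phi_2$ exactly, by \eqref{res}.

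By \eqref{env} and \eqref{box}, $\Box w$ equals the resonant part of \eqref{cubic} up to $O(\delta^{11/2})$.

{\bf The error.} Let $w'$ be the sum of the nonresonant terms in \eqref{cubic}, each divided by $-\langle\kappa,\kappa\rangle$. Then $\partial w'=O(\delta^{9/2})$, and $\Box w'$ equals the nonresonant part up to $O(\delta^{11/2})$. The quartic remainder of $\mathcal N$ is $O(\delta^6)$. Thus $\widetilde W=\partial(w+w')$ solves \eqref{W} up to $O(\delta^{11/2})$.

The linear flow of \eqref{W} is unitary at each frequency, so it preserves $|\cdot|_K$. On a ball of radius $O(\delta^{3/2})$, the Lipschitz constant of $\mathcal N$ is $O(\delta^3)$. Let $e=|W-\widetilde W|_K$. As long as $e\le\delta^{3/2}$, \eqref{data} and Duhamel's formula give
\[
e(t)\lesssim\delta^3+\delta^{11/2}t+\delta^3\int_0^te(t')\,dt' .
\]
Hence $e\lesssim\delta^{5/2}$ for $t\le\tau_1\delta^{-3}$, and $Z=W+O(\delta^3)$. This closes the continuity argument. The solution extends to the whole interval by Lemma \ref{local}.
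\end{proof}

\section{Flux Estimate for One Quartet}

We next show that one quartet evolves globally and then separates, provided that the packets $1,2,3$ are weak. No smallness is required of packet $0$.

\begin{lemma}\label{flux}
Consider \eqref{env} for one quartet with $\lambda_2<\lambda_0<\lambda_1<\lambda_3$ and smooth data supported in $[-R,R]$. Put $N_w=N_1+N_2+2N_3$ and $\gamma=\min_{j\ne l}|\lambda_j-\lambda_l|$. If $4|\nu|N_w\le\gamma$ initially, then the solution is global and smooth, and:

{\rm(i)} the terms \eqref{Q} vanish for $\tau>2R/(\lambda_1-\lambda_0)$;

{\rm(ii)} if $\lambda_0=0$, $a_2(0)=0$, and $a_1(0)$, $a_3(0)$ vanish for $y\le0$, then there is $\alpha\in\R$ such that
\[
N_2(\infty)\ge\int_{y<\lambda_1\tau}|a_2(\tau,y)|^2dy\quad(\tau\ge0),\qquad
a_0(\infty,y)=e^{i\alpha}a_0(0,y)\quad(y\le0).
\]
\end{lemma}

\begin{proof}
The equations give the Manley--Rowe relations
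\begin{equation}\label{MR}
D_1|a_1|^2=D_2|a_2|^2=-D_0|a_0|^2=-D_3|a_3|^2 .
\end{equation}
In particular, $N_w$ is conserved.

Let $j\ne l$ belong to $\{1,2,3\}$. One of $|a_l|^2\pm|a_j|^2$ is a conserved density. Integrate it to the right of a line of speed $\lambda_j$, through which $a_j$ has no flux. This gives $\int|a_l|^2d\tau\le2N_w/\gamma$ along the line. Along a line of speed $\lambda_0$, the conserved density $|a_1|^2-|a_2|^2$ gives
\[
\int\big((\lambda_1-\lambda_0)|a_1|^2+(\lambda_0-\lambda_2)|a_2|^2\big)\,d\tau\le2N_w ,
\]
and both coefficients are positive. So along each characteristic of $a_j$, two of the three factors of $\mathcal Q_j$ are controlled in $L^2_\tau$. On any compact interval of existence,
\[
\max_j\sup|a_j|\le\max_j\sup|a_j(0)|+\frac{2|\nu|N_w}\gamma\max_j\sup|a_j| .
\]
The solution is therefore bounded, hence global and smooth.

The right sides for $a_0$ and $a_2$ are $O(|a_0|+|a_2|)$, and their speeds are at most $\lambda_0$. So both vanish for $y>R+\lambda_0\tau$. Likewise, $a_1$ and $a_3$ vanish for $y<-R+\lambda_1\tau$. Each term in \eqref{Q} contains a factor from both pairs, and (i) follows.

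In (ii), the same argument gives $a_1=a_3=0$ for $y\le\lambda_1\tau$. There $|a_2|$ is transported to the left, which proves the inequality. Also, $\int_0^\infty|a_2(\tau,y)|^2d\tau$ is independent of $y\le0$, and $\partial_\tau a_0=i\mu_{02}|a_2|^2a_0$ for such $y$. This proves the last claim.
\end{proof}

\section{Amplification of a Weak Packet}

Where $a_0$ is constant and much larger than the other amplitudes, a quartet will reduce to the three-wave system
\begin{equation}\label{3w}
D_1f_1=f_2f_3,\qquad D_2f_2=f_1f_3,\qquad D_3f_3=-f_1f_2,\qquad D_j=\partial_s+V_j\partial_x .
\end{equation}
We need a solution whose output in wave $2$ is much larger than its input in wave $1$.

\begin{lemma}\label{amp}
There is an absolute constant $C_0$ with the following property. For any $V_2<V_1<V_3$ and $\Gamma\ge1$, there are a smooth real solution of \eqref{3w} and $S>0$ such that $f_2(0)=0$, the supports of $f_3(0)$ and $f_1(0)$ lie in disjoint compact subintervals of $(0,\infty)$, in this order from left to right, and
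\[
\int f_1(0)^2\le C_0\Gamma^{-2}m_*,\qquad \int f_3(0)^2\le e^{C_0\Gamma}m_*,\qquad
m_*:=\int_{x<V_1S}f_2(S,x)^2dx>0 .
\]
\end{lemma}

\begin{proof}
{\bf The speeds $(V_1,V_2,V_3)=(0,-1,1)$.} Fix a nonzero $\varphi\in C_c^\infty((0,1);[0,1])$. Take the data
\[
f_1=\varepsilon\varphi(x),\qquad f_2=0,\qquad f_3=\Gamma\varphi(x+2),\qquad \varepsilon=ce^{-21\Gamma},
\]
where $c$ is a small absolute constant. As in Lemma \ref{flux}, along each characteristic the other two waves are bounded in $L^2_s$, so the solution is global. Outside the cone $|x|\le s$, and in particular for $s<0$, it coincides with the freely transported data. For $s\ge0$ and $x\le-2$ we have $f_1=f_3=0$.

Let $f_3^0=\Gamma\varphi(x+2-s)$. Let $(g_1,g_2)$ solve the first two equations, with the same data and with $f_3$ replaced by $f_3^0$. On $0\le s\le6$, a continuity argument starting from $|f_3|\le2\Gamma$ gives in turn
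\[
|f_1|,|f_2|\le\varepsilon e^{12\Gamma},\qquad |f_3-f_3^0|\le6\varepsilon^2e^{24\Gamma},\qquad
|f_2-g_2|\le36\varepsilon^3e^{42\Gamma}=36c^2\varepsilon .
\]
Since $f_3^0\ge0$, we have $g_2\ge0$ and $g_1\ge\varepsilon\varphi$. Therefore
\[
g_2(6,x)\ge\varepsilon\Gamma h(x),\qquad h(x)=\int_0^6\varphi(x+6-s)\varphi(x+8-2s)\,ds .
\]
The fixed function $h$ is nonzero and has compact support in $x<-2$. For small $c$, the integral of $f_2(6)^2$ over this support is $\gtrsim\varepsilon^2\Gamma^2$. That part of wave $2$ is freely transported for all $s\ge6$. The incoming integrals of $f_1^2$ and $f_3^2$ are at most $\varepsilon^2$ and $\Gamma^2$. These three quantities have the required ratios.

{\bf General speeds.} Choose $c_j>0$ with $c_2D_2+c_3D_3=2c_1D_1$. A linear change of $(s,x)$ turns the fields $c_jD_j$ into those of the first case. Multiplying the $j$th component of the above solution by $(c_j/(c_1c_2c_3))^{1/2}$ gives a solution of \eqref{3w}. The three quantities are fluxes of the vector fields $f_j^2D_j$, so they are all multiplied by the same constant.

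The cone becomes $V_2s\le x\le V_3s$, $s\ge0$. At $s=-1$, then, wave $2$ vanishes and wave $3$ lies strictly to the left of wave $1$. Translate in time and space so that this becomes the initial time and both supports lie in $(0,\infty)$. The freely transported part of wave $2$ eventually lies in $x<V_1s$. It remains to take $S$ large.
\end{proof}

\section{Construction of the Network}

A \emph{network} is a smooth family of solutions $a_j(\tau,y,\theta)$ of \eqref{env}, for $\tau\ge0$ and $0\le\theta\le1$, whose packets have square wave vectors and distinct speeds, with
\[
a_j(0,y,\theta)=\theta a_j(0,y,1).
\]
We require closed sets $\Sigma_j\subset[0,\infty)\times\R$, bounded on bounded time intervals and containing the support of $a_j$ for every $\theta$, such that:
\begin{itemize}
\item[(N1)] three different sets $\Sigma_j$ have a common point only if their indices lie in one listed quartet;
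\item[(N2)] their sections are pairwise disjoint at $\tau=0$, and for all $\tau\ge\tau_0$, with some $\tau_0$, they are pairwise disjoint intervals moving with speeds $\lambda_j$.
\end{itemize}
For $\tau\ge\tau_0$ we have $a_j(\tau,y,1)=b_j(y-\lambda_j\tau)$, and we call $b_j$ the outgoing shape. The initial and final actions at $\theta=1$ are denoted by $N_j^{\inn}$ and $N_j^{\out}$.

The first lemma converts part of a thin slice of one outgoing packet.

\begin{lemma}\label{coll}
Let $k_0$ be a sufficiently large square, $\omega=|k_0|$, and let $k_1,k_2,k_3$ be given by Lemma \ref{quartet}. There are $c,R>0$ and $\sigma\in(0,1)$, depending only on $k_0$, for which the following holds.

Suppose that a network has a packet, labelled $0$, with wave vector $k_0$ and outgoing shape $b$. Suppose that $b(y_*)\ne0$ and
\begin{equation}\label{flat}
|b(y)/b(y_*)-1|\le\sigma^2\qquad\text{for }|y-y_*|\le R\ell .
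\end{equation}
Then, except for finitely many $\ell>0$, one can add three packets with wave vectors $k_1,k_2,k_3$ and one quartet, and obtain a network in which $m=N_2^{\out}$ satisfies
\begin{equation}\label{cost}
m\ge c\ell|b(y_*)|^2,\qquad \sum_{j=1}^3\omega_jN_j^{\inn}\le\frac{C\,m\,\omega}{(\log\omega)^2},\qquad N_1^{\out}\ge m ,
\end{equation}
with $C$ absolute. The initial data of the old packets are unchanged. The action $N_0^{\out}$ decreases by $m$, and the other old final actions are unchanged. On $y\le y_*$, the new outgoing shape of packet $0$ is $b$ times a constant of modulus one.
\end{lemma}

\begin{proof}
Let $V_j$ be the speeds of Lemma \ref{quartet}. Take $f_j$, $S$ and $m_*$ from Lemma \ref{amp}, with $\Gamma=(\log\omega)/(2C_0)$. Choose $R$ so that the domain of influence of the supports of the $f_j(0)$ stays in $|x|<R$ for $0\le s\le S$.

{\bf The collision.} We first consider the four packets alone, at $\theta=1$. Multiplying $a_0$ and $a_3$ by opposite constant phases, we may assume that $\beta=b(y_*)>0$. Put
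\[
\lambda_j=\lambda_0+\sigma\ell\beta^2V_j,\qquad
\tau=\tau_*+\frac{s}{\sigma\beta^2},\qquad y=y_*+\lambda_0\tau+\ell x ,
\]
where the time $\tau_*$ will be chosen last. The new speeds differ from all old ones except for finitely many $\ell$. Write
\[
a_0=\beta B_0,\qquad a_j=\sigma\beta e^{i\vartheta_j}B_j,\qquad
\vartheta_j=\sigma^{-1}\big(\mu_{j0}s+\eta_j(x-V_js)\big)\quad(j=1,2,3),
\]
where $\eta_3=0$ and $\eta_1=-\eta_2=(\mu_{10}+\mu_{20}-\mu_{30})/(V_1-V_2)$. Then $\vartheta_3=\vartheta_1+\vartheta_2$, so these phases remove the frequency shifts caused by the strong packet.

With the additional unknown $\rho=(|B_0|^2-1)/\sigma$, system \eqref{env} becomes
\begin{equation}\label{B}
\begin{split}
(\partial_s+V_1\partial_x)B_1&=i\mu_{10}\rho B_1+i\nu B_0B_3\bar B_2+O(\sigma),\\
(\partial_s+V_2\partial_x)B_2&=i\mu_{20}\rho B_2+i\nu B_0B_3\bar B_1+O(\sigma),\\
(\partial_s+V_3\partial_x)B_3&=i\mu_{30}\rho B_3+i\nu\bar B_0B_1B_2+O(\sigma),\\
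\partial_sB_0&=O(\sigma),\qquad
\partial_s\rho=2\sigma\operatorname{Re}(i\nu\bar B_0\bar B_3B_1B_2).
\end{split}
\end{equation}
Here $O(\sigma)$ stands for cubic polynomials in the $B_j,\bar B_j$ with coefficients of size $O(\sigma)$. Prescribe
\[
(B_1,B_2,B_3)=\nu^{-1}(f_1,f_2,-if_3)\qquad\text{at }s=0 .
\]
For $s\le0$, packets $1$ and $3$ are disjoint and $a_2=0$, so only the phases change. Thus
\[
B_0(0,x)=\frac{b(y_*+\ell x)}\beta\exp\Big(i\sigma\sum_{l=1,3}\mu_{0l}\int_{-\infty}^0|B_l(0,x-V_ls)|^2ds\Big).
\]
The exponential is constant for $x\le0$. By \eqref{flat}, $B_0(0)=1+O(\sigma)$ and $\rho(0)=O(\sigma)$ on $|x|\le R$.

Since $B_0$ and $\rho$ do not propagate, \eqref{B} is a closed system on $[0,S]\times[-R,R]$. For $\sigma=0$ it has the solution $B_0=1$, $\rho=0$, $(B_1,B_2,B_3)=\nu^{-1}(f_1,f_2,-if_3)$. Gronwall's inequality along characteristics gives $B_2=\nu^{-1}f_2+O(\sigma)$ on this rectangle, with constants depending only on $k_0$.

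Moreover, $N_w=O(\sigma^2\beta^2\ell)$ and $\gamma\gtrsim\sigma\beta^2\ell$. Fix $\sigma$ so small that Lemma \ref{flux} applies from time $\tau_*$ on, in the frame moving with speed $\lambda_0$, and gives
\[
m\ge\tfrac12\sigma^2\beta^2\ell\,\nu^{-2}m_* .
\]
Lemma \ref{amp} then yields
\[
N_1^{\inn}\le2C_0\Gamma^{-2}m,\qquad N_2^{\inn}=0,\qquad N_3^{\inn}\le2\omega^{1/2}m .
\]
Since $\omega_3\le C_1$, these bounds and \eqref{MR} prove \eqref{cost} and the change of $N_0^{\out}$. The claim about the outgoing shape follows from Lemma \ref{flux}(ii).

{\bf Insertion into the network.} Before $\tau_*$, let $\Sigma_1$ and $\Sigma_3$ be the disjoint strips swept out by the two supporting intervals, and let $\Sigma_2$ be empty. From $\tau_*$ until the time given by Lemma \ref{flux}(i), let all four sets be the domain of influence of an interval containing their sections at $\tau_*$. Afterwards, move each section with its own speed. There is $S_1$, independent of $\tau_*$, such that these four sets are pairwise disjoint outside the window $|\tau-\tau_*|\le S_1$.

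All speeds are distinct. So if $\tau_*$ is large, the new strips meet no old packet before the old time $\tau_0$. For the same reason, the other old packets are far from the four sets during the window, and they never meet $\Sigma_0$ after $\tau_0$. At any time after $\tau_0$ outside the window, a point lies in at most one of the four sets and at most one other set. This proves (N1) and (N2).

The additional crossings involve two packets at a time, so they change only phases, and packet $0$ takes no part in them. We may therefore choose the phases of $a_1$ and $a_3$ at $\tau=0$ so that they have the prescribed values at $\tau_*$.

For $\theta<1$, multiply these initial data by $\theta$. At time $\tau_*$ the supports lie in the same sets, and $N_w$ is multiplied by $\theta^2$. Lemma \ref{flux} again gives a global solution supported in the sets $\Sigma_j$. It depends smoothly on $\theta$ because the system is semilinear.
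\end{proof}

\begin{lemma}\label{absorb}
By finitely many applications of Lemma \ref{coll} to packet $0$, its final action can be made arbitrarily small.
\end{lemma}

\begin{proof}
It suffices to remove a fraction of $N_0^{\out}$ that depends only on $k_0$, and then to repeat. Assume $b\ne0$. Choose $\beta_0>0$ so that the compact set $E=\{|b|\ge\beta_0\}$ carries at least half of $N_0^{\out}$. By uniform continuity there is $\ell_0$ such that \eqref{flat} holds for every $y_*\in E$ and $\ell\le2\ell_0$.

Let $y_1=\max E$ and $y_{i+1}=\max\{y\in E:y\le y_i-2R\ell_0\}$, as long as this set is nonempty. Apply Lemma \ref{coll} at $y_1,y_2,\dots$ in this order, each time with some $\ell\in(\ell_0/2,\ell_0)$. This is allowed because a step changes the shape to its left only by a constant phase.

The intervals $[y_i-2R\ell_0,y_i]$ cover $E$, and $|b|\le2|b(y_i)|$ on the $i$th one. The action removed is therefore at least
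\[
\frac{c\ell_0}2\sum_i|b(y_i)|^2\ge\frac c{16R}\int_E|b|^2\ge\frac c{32R}N_0^{\out}.\qedhere
\]
\end{proof}

We have no useful bound on the number of collisions. Their total cost, however, can be bounded independently of the starting frequency.

\begin{lemma}\label{net}
For every $\eta\in(0,1)$ there is an integer $\Lambda_0$ with the following property. For every integer $n$ with $n^2>\Lambda_0$ and every $\eta'>0$, there is a network with frequencies at most $n^2$ such that:

{\rm(i)} initially one packet has wave vector $(n^2,0)$ and energy $1$, and all the others have total energy at most $\eta/4$;

{\rm(ii)} $\sum_{\omega_j>\Lambda_0}\omega_jN_j^{\out}\le\eta'$.
\end{lemma}

\begin{proof}
Start from a single free packet with wave vector $(n^2,0)$ and energy $1$. For $\omega=n^2,n^2-1,\dots,\Lambda_0+1$ in turn, apply Lemma \ref{absorb} to the finitely many packets of frequency $\omega$, until their total final energy is below $\eta'/n^2$. If $\Lambda_0$ is large, this creates only packets of smaller frequency. So the process ends, and (ii) holds.

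Let $E_+$ be the total initial energy of the added packets. Set
\[
h(\omega)=\big(\log(e+\omega)\big)^{-1/2},\qquad \mathcal E=\sum_j\omega_jh(\omega_j)N_j^{\out}.
\]
Recall that $\omega_1+\omega_2\ge\omega$ and $\omega_1,\omega_2\le2\omega/3$. Hence a collision at frequency $\omega$ increases $\mathcal E$ by at least
\[
m\big(\omega_1h(\omega_1)+\omega_2h(\omega_2)-\omega h(\omega)\big)
\ge m\omega\big(h(2\omega/3)-h(\omega)\big)\gtrsim\frac{m\,\omega}{(\log\omega)^{3/2}} .
\]
Compare this with \eqref{cost} and sum over all collisions. Since $h\le1$ and energy is conserved, the final value of $\mathcal E$ is at most $1+E_+$. Thus
\[
E_+\le C(\log\Lambda_0)^{-1/2}(1+E_+),
\]
with $C$ absolute. This gives (i) when $\Lambda_0$ is large in terms of $\eta$.
\end{proof}

\section{The Energy Cascade}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\Lambda=\Lambda_0+1$. We choose $n$ first, then $\eta'$ and the network of Lemma \ref{net}, then $\chi$, and finally $\delta$.

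The reversed amplitudes $\bar a_j(\tau_0-\tau,-y,\theta)$ solve \eqref{env} on $[0,\tau_0]$. They satisfy \eqref{sparse} and vanish at $\theta=0$. Define $w$ from them by \eqref{w}, and let $u$ be the solution of Lemma \ref{WKB} on $[0,T]$, where $T=\tau_0\delta^{-3}$.

Since $|Z|_K\lesssim\delta^{3/2}$ and $u=Z\circ X^{-1}$, we have $\|u\|_{C^K}\lesssim\delta^{3/2}$. On $\WG$ we also have $\|u\|_{H^K}\lesssim\delta^{1/2}$. Both are below $\epsilon$ for small $\delta$.

At $t=0$ and $t=T$ the packets are disjoint. By \eqref{w}, packet $j$ contributes
\[
4\delta^3\iota^{-2}\Big(\omega_j\int N_j\big|_{\theta=\chi(x_h)}\,dx_h+o(1)\Big)
\]
to $\|\partial w\|^2$ as $\delta\to0$, where the integral is over $\T^2$ or $\R^2$. The total energy of the network with parameter $\theta$ lies between $\theta^2$ and $2\theta^2$.

{\bf The initial time.} By \eqref{data} and Lemma \ref{prof}, the packets with $\omega_j\le\Lambda_0$ contribute only $o(\|u_0\|)$ to $\|\Pi_{>\Lambda}u_0\|_{H^K}$. Lemma \ref{net}(ii) gives
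\[
\frac{\|\Pi_{>\Lambda}u_0\|_{H^K}^2}{\|u_0\|^2}\le
C_Kn^{4K}\Big(\eta'+\frac{|\{0<\chi<1\}|}{|\{\chi=1\}|}\Big)+o(1).
\]
For given $n$, this is less than $\epsilon^2$ if $\eta'$ is small, $\chi$ has a thin transition region, and $\delta$ is small.

{\bf The final time.} Let $f$ be the contribution to $\partial w(T)$ of the distinguished packet in Lemma \ref{net}(i). That lemma and Lemma \ref{WKB} give
\[
\|Z(T)-f\|\le\big(\tfrac12\sqrt\eta+o(1)\big)\|f\|,\qquad \|f\|\le(1+o(1))\|u_0\| .
\]
Put $g=-n^{-4}\partial_1f$. Then $\|f-\partial_1g\|=o(\|f\|)$ and $\|g\|=(n^{-2}+o(1))\|f\|$.

Let $\varphi$ have norm one and frequencies at most $M$. The map $X=X(T)$ preserves volume and $|\partial_1X|\le2$, so $\|\partial_1(\varphi\circ X)\|\le2M$. Changing variables and integrating by parts,
\[
\Big|\int u(T)\cdot\varphi\,dx\Big|=\Big|\int Z(T)\cdot(\varphi\circ X)\,d\xi\Big|
\le\Big(\frac{\sqrt\eta}2+\frac{2M}{n^2}+o(1)\Big)\|u_0\| .
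\]
Choose $n^2>\max(\Lambda_0,8M/\sqrt\eta)$. Then the frequencies up to $M$ carry at most the energy $\eta\|u_0\|^2$. Conservation of energy gives \eqref{cascade}.
\end{proof}

\section{Generic Growth on the Waveguide}

The solutions just constructed on $\WG$ have very little energy. We amplify their effect by placing many copies far apart.

\begin{lemma}\label{sup}
Let $u$ and $u'$ be smooth solutions on $[0,T]\times\WG$ with data in $\mathcal A$, those of $u'$ being compact. Let $u'_L$ be the translate of $u'$ by $Le_3$. For large $L$ there is a solution $u^L$ on $[0,T]$, with data in $\mathcal A$, such that $u^L-u-u'_L\to0$ in $C([0,T];H^\infty)$ as $L\to\infty$. Its data have compact support if those of $u$ do.
\end{lemma}

\begin{proof}
Let $\Psi_L$ be the inverse of the initial deformation of $u'_L$. Define
\[
v_0^L=v_0+v'_L(0),\qquad (F_0^L)^{-1}=(F_0^{-1}\circ\Psi_L)\nabla\Psi_L .
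\]
This matrix has determinant one, and its rows are pullbacks of closed forms. So the data belong to $\mathcal A$.

Outside a translate of a fixed compact set, $\Psi_L$ is the identity. On that translate, $F_0-I$ tends to zero with all its derivatives. Hence $u_0^L-u_0-u'_L(0)\to0$ in $H^\infty$.

The sum $u+u'_L$ solves \eqref{E} up to terms that are bilinear in $u$ and $u'_L$. These tend to zero in $H^\infty$, uniformly on $[0,T]$, because both orbits are compact. Lemma \ref{local} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Write $\|u\|_*=\|\log(e+|D|)u\|$, so that $\|u\|_*\le C_s\|u\|_{H^s}$ for every $s>0$. For $B\in\mathbb N$, let $\mathcal C_B\subset\mathcal A$ be the set of data whose solution is global and satisfies $\|u(t)\|_*\le B$ for all $t\ge0$. We claim that $\mathcal C_B$ is nowhere dense.

Fix $u_0\in\mathcal C_B$, $K\ge3$ and $\epsilon\in(0,1)$. Apply Theorem \ref{T1} with $\eta=1/2$. For any $M$, it gives a solution $u'$ with compact data such that
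\[
\|u_0'\|_{H^K}\le\frac\epsilon4,\qquad \|u_0'\|_{H^K}\le C_K\|u'_0\|,\qquad
\|u'(T)\|_*\ge\frac{\log(e+M)}{\sqrt2}\|u'_0\| .
\]
The constant $C_K$ is independent of $M$, because $\Lambda$ is.

Choose an integer $J$ with $\epsilon/4\le\sqrt J\,\|u'_0\|_{H^K}\le\epsilon/2$. Add $J$ copies of $u'$ to $u$, one after another, by Lemma \ref{sup}. Distant translates are asymptotically orthogonal. We thus obtain a solution $\tilde u$ on $[0,T]$ with
\begin{equation}\label{grow}
\|\tilde u_0-u_0\|_{H^K}\le\epsilon,\qquad
\|\tilde u(T)\|_*\ge\frac{\epsilon\log(e+M)}{4\sqrt2\,C_K}-B-1 .
\end{equation}
For large $M$ the last quantity exceeds $B$. By Lemma \ref{local}, a whole neighborhood of $\tilde u_0$ then misses $\mathcal C_B$. Since $K$ and $\epsilon$ are arbitrary, the claim follows.

The space $\mathcal A$ is complete. By Baire's theorem,
\[
\mathcal G=\mathcal A\setminus\bigcup_B\overline{\mathcal C_B}
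\]
is a dense $G_\delta$ set. For $u_0\in\mathcal G$, either $T^*<\infty$ and the $H^3$ norm is unbounded, or the solution is global and $\|u(t)\|_*$ is unbounded. This proves the first two assertions. The last one is \eqref{grow} with $u_0=0$ and $M$ large.
\end{proof}

\end{document}
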